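\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\V}{\mathcal V}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\bP}{\mathbf P}
\newcommand{\bT}{\mathbf T}
\newcommand{\bD}{\mathbf D}
\newcommand{\bS}{\mathbf S}
\newcommand{\bU}{\mathbf U}
\newcommand{\size}{\operatorname{size}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Bilinear Fourier restriction to convex and monotone sets}
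\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the characteristic function of every planar convex set is a bilinear Fourier multiplier from $L^{p_1}(\R)\times L^{p_2}(\R)$ to $L^p(\R)$ for all H\"older exponents $1<p_1,p_2,p<\infty$, with a bound independent of the set. For the disc this is the exact range. For the lacunary polygon, and uniformly for epigraphs of nondecreasing functions, the estimate extends to $p>2/3$. The proof dominates the trilinear form by a product of three variational Carleson operators.
\end{abstract}

\maketitle

\section{Introduction}

The bilinear Fourier restriction to a measurable set $D\subset\R^2$ is the operator
\[
T_D(f_1,f_2)(x)=\int_D\widehat{f_1}(\xi_1)\,\widehat{f_2}(\xi_2)\,e^{2\pi\ii x(\xi_1+\xi_2)}\dd\xi_1\dd\xi_2 .
\]
We ask for which sets and exponents it obeys, on Schwartz functions, the estimate
\begin{equation}\label{holder}
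\|T_D(f_1,f_2)\|_p\le C\|f_1\|_{p_1}\|f_2\|_{p_2},\qquad \frac1p=\frac1{p_1}+\frac1{p_2}.
\end{equation}
We write $p_3=p'$ when $p\ge1$. The \emph{Banach range} is $1<p_1,p_2,p_3<\infty$, and the \emph{locally $L^2$ range} is $2\le p_1,p_2,p_3<\infty$.

Half-planes give the bilinear Hilbert transforms, which were bounded by Lacey and Thiele \cite{LT1,LT2}. These operators degenerate as the boundary line approaches one of the three directions in which $\xi_1$, $\xi_2$ or $\xi_1+\xi_2$ is constant. Bounds uniform in the slope were proved in various ranges in \cite{T,GL1,Li,MTT}, and in the full expected range by Uraltsev and Warchalski \cite{UW}.

Much less has been known for other convex sets. In the locally $L^2$ range, Muscalu \cite{M} treated the parabola and Grafakos and Li \cite{GL2} the disc. Demeter and Gautam \cite{DG} went beyond that range for a lacunary polygon, reaching $1<p_1<2<p_2,p_3<\infty$. They suggested that the disc should be bounded wherever the bilinear Hilbert transforms are uniformly bounded. Saari and Thiele \cite{ST} treated an exponential curve in the open locally $L^2$ range, and raised the question of general convex sets. Ciccone \cite{C} added further curves in the locally $L^2$ range, and further polygons in a range like that of \cite{DG}. Chen, Hsu and Lin \cite{CHL} obtained locally $L^2$ bounds for symbols singular along Lipschitz curves that avoid the degenerate directions. To our knowledge, no estimate was known for the disc outside the locally $L^2$ range, and none for general convex sets at any exponent.

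In this paper we settle both problems: every convex set satisfies \eqref{holder} in the whole Banach range. What the proof uses is that the boundary consists of boundedly many arcs along which $\xi_1$, $\xi_2$ and $\xi_1+\xi_2$ are all monotone. No control on the variation of the slope is needed.

The one deep result that we use is the variation norm Carleson theorem of Oberlin, Seeger, Tao, Thiele and Wright \cite{OSTTW}. We measure the size of a tile by the $r$-variation of the partial Fourier integrals across its frequency interval. This quantity is essentially constant on the spatial interval of the tile, and its $r$-th power is superadditive in frequency. The number of trees above a point can therefore be bounded pointwise, with no Bessel inequality. The main work is a single tree estimate for this notion of size that holds for an arbitrary monotone curve.

Several ingredients come from earlier work. Sizes and trees go back to \cite{LT1,LT2}, and we use continuous tents as in Do and Thiele \cite{DT}. Summation by parts along a degenerate tree, with errors charged to the spatial boundary of the tree, is a theme of \cite{T,MTT}. Variational and maximal estimates were applied to staircase multipliers in \cite{ST,C}, and Oberlin \cite{O} used \cite{OSTTW} in place of Rubio de Francia's inequality for a linear problem. Finally, $T_D$ is an iterated integral of two paths of partial Fourier integrals, as in \cite{DMT}, and our condition \eqref{young} is the one familiar from Young integration and rough paths \cite{Y,Ly}.

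\section{The main theorems}\label{sec:main}

\begin{theorem}\label{convex}
Let $1<p_1,p_2,p<\infty$. Then \eqref{holder} holds for every convex set $D\subset\R^2$, with $C$ depending only on $p_1,p_2$. If $D$ is a disc, then \eqref{holder} fails for all other $p_1,p_2\in[1,\infty]$.
\end{theorem}

The restriction $p>1$ is caused by tangents of slope $-1$.

\begin{theorem}\label{lac}
Let $0<\delta<1$, and let $D$ be a convex set such that, wherever $\partial D$ has a unique supporting line, the slope of this line is not in $(-1-\delta,-1+\delta)$. Then \eqref{holder} holds whenever
\begin{equation}\label{range}
1<p_1,p_2<\infty,\qquad p>2/3,
\end{equation}
with $C$ depending only on $p_1,p_2,\delta$.
\end{theorem}

The lacunary polygon of \cite{DG} has vertices $(\pm\cos(\pi2^{-\mu}),\pm\sin(\pi2^{-\mu}))$, $\mu\ge1$. Its edges have slopes $\pm\cot(3\pi2^{-\mu-2})$, so Theorem \ref{lac} applies to it with $\delta=1/3$.

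Call a set $D$ \emph{monotone} if $(\xi_1,\xi_2)\in D$, $\xi_1'\le\xi_1$ and $\xi_2'\ge\xi_2$ imply $(\xi_1',\xi_2')\in D$. Up to null sets, these are the epigraphs $D_\gamma=\{\xi_2>\gamma(\xi_1)\}$ of nondecreasing functions $\gamma:\R\to[-\infty,\infty]$.

\begin{theorem}\label{monotone}
Let $p_1,p_2\in[1,\infty]$. Then \eqref{holder} holds for all monotone sets $D$, with $C$ independent of $D$, if and only if \eqref{range} holds.
\end{theorem}

For half-planes, the sufficiency of \eqref{range} is the main theorem of \cite{UW}, which we do not use. We do not claim that \eqref{range} is necessary for an individual set such as a half-plane or the lacunary polygon. Nor do we study weak type bounds at $p=2/3$; see \cite{DP} for symbols singular along a fixed line.

We now state the inequality behind these results. For an interval $\omega$ let $\pi_\omega f=(\chi_\omega\widehat f\,)^\vee$. For $f\in L^2(\R)$ and $1\le r<\infty$ put
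\[
V^r_\omega f(x)=\sup\Big(\sum_n|\pi_{\omega_n}f(x)|^r\Big)^{1/r},\qquad V^rf=V^r_\R f,
\]
where the supremum is over finite families of nonoverlapping bounded intervals $\omega_n\subset\omega$. Let $\X$ be the class of functions with $\widehat f\in L^1\cap L^2$. Throughout, $r_1,r_2,r_3\in[1,\infty)$ satisfy
\begin{equation}\label{young}
\frac1{r_1}+\frac1{r_2}+\frac1{r_3}>1 .
\end{equation}

\begin{theorem}\label{domination}
If $D$ is convex or monotone and $f_1,f_2,f_3\in\X$, then
\[
\Big|\int T_D(f_1,f_2)\,\overline{f_3}\Big|\le C_{r_1,r_2,r_3}\int V^{r_1}f_1\cdot V^{r_2}f_2\cdot V^{r_3}f_3 .
\]
\end{theorem}

The case of half-planes in the next statement extends \cite[Theorem 2.2]{DG} to the Banach range.

\begin{corollary}\label{sums}
For each $i=1,2,3$ let $(\omega^i_\mu)_\mu$ be pairwise disjoint bounded intervals. Let $m^i_\mu$ vanish off $\omega^i_\mu$ and have total variation at most $1$, and put $f^i_\mu=(m^i_\mu\widehat{f_i})^\vee$, where $f_i$ is a Schwartz function. Let each $D_\mu$ be convex or monotone. Then, in the Banach range,
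\[
\sum_\mu\Big|\int T_{D_\mu}(f^1_\mu,f^2_\mu)\,\overline{f^3_\mu}\Big|\le C_{p_1,p_2}\prod_{i=1}^3\|f_i\|_{p_i}.
\]
\end{corollary}

The positive results all rest on an estimate for a model form, which we now construct. An \emph{$L$-curve} is a pair $\gamma_1,\gamma_2$ of increasing homeomorphisms of $\R$ whose sum $\gamma_3=\gamma_1+\gamma_2$ satisfies
\begin{equation}\label{curve}
t'-t\le\gamma_3(t')-\gamma_3(t)\le L(t'-t)\qquad(t<t').
\end{equation}
Each $\gamma_i$ is then $L$-Lipschitz, but $\gamma_1$ and $\gamma_2$ may be arbitrarily flat. Fix an $L$-curve and $f_1,f_2,f_3\in L^2$. For symbols $a(u)$ and $c(u,v)$ define
\begin{gather*}
f_i[a]=\big((a\circ\gamma_i^{-1})\widehat{f_i}\,\big)^\vee,\\
T[c](x)=\iint c(\gamma_1^{-1}(\xi_1),\gamma_2^{-1}(\xi_2))\,\widehat{f_1}(\xi_1)\widehat{f_2}(\xi_2)\,e^{2\pi\ii x(\xi_1+\xi_2)}\dd\xi_1\dd\xi_2 .
\end{gather*}
If $c$ vanishes off $J\times J$ for a compact interval $J$, then $T[c]$ has spectrum in $\gamma_1(J)+\gamma_2(J)=\gamma_3(J)$. The region above the curve corresponds to $c=\chi_{\{u<v\}}$, and we set
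\[
\Lambda=\iint_{\gamma_1^{-1}(\xi_1)<\gamma_2^{-1}(\xi_2)}\widehat{f_1}(\xi_1)\widehat{f_2}(\xi_2)\overline{\widehat{f_3}(\xi_1+\xi_2)}\dd\xi_1\dd\xi_2 .
\]
This integral converges absolutely if one of the $f_i$ lies in $\X$.

Fix a smooth $\phi_2\ge0$ supported in $[\frac18,\frac14]$ and put $\phi_1(y)=\phi_2(-y)$. The function $\eta(y)=\int\phi_1(z)\phi_2(z+y)\dd z$ is supported in $[\frac14,\frac12]$, and we normalize $\int\eta(y)\dd y/y=1$. Let
\[
\Theta(y)=1-\int_{-\infty}^y\eta(z)\frac{\dd z}z,\qquad \Theta_k(y)=\Theta(2^{-k}y).
\]
Thus $\Theta=1$ on $(-\infty,\frac14]$, $\Theta=0$ on $[\frac12,\infty)$, and for $k<l$
\begin{equation}\label{repro}
\int_{2^k}^{2^l}\int_\R\phi_1\Big(\frac{u-t}s\Big)\phi_2\Big(\frac{v-t}s\Big)\frac{\dd t\dd s}{s^2}=\Theta_l(v-u)-\Theta_k(v-u).
\end{equation}
Fix also a smooth $\phi_3$ supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. For $x,t\in\R$ and $s>0$ put
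\[
F_i(x,t,s)=f_i\Big[\phi_i\Big(\frac{\cdot-t}s\Big)\Big](x),\qquad \Phi=F_1F_2\overline{F_3},\qquad \mathrm d\nu=\mathrm dx\,\frac{\mathrm dt\dd s}{s^2}.
\]
We have $|F_1|\lesssim s^{1/2}\|f_1\|_2$ and $\iint|F_i|^2\dd x\dd t/s\lesssim\|f_i\|_2^2$, so $\Phi$ is $\nu$-integrable on $\{2^{-K}\le s<2^K\}$. The spectrum of $F_1F_2$ lies in $\gamma_3([t-\frac s4,t+\frac s4])$, whence $\int\Phi\dd x=\int F_1F_2\overline{f_3}\dd x$. If one of the $f_i$ lies in $\X$, then \eqref{repro} and dominated convergence give
\begin{equation}\label{rep}
\Lambda=\lim_{K\to\infty}\int_{2^{-K}\le s<2^K}\Phi\dd\nu .
\end{equation}
For $2^k\le s<2^{k+1}$, let $I(x,s)$ be the dyadic interval of length $2^{-k}$ containing $x$.

\begin{theorem}\label{model}
Let $G\subset\R$ be nonempty, and put $W_i=\min(V^{r_i}f_i,\,\sup_GV^{r_i}f_i)$. Then for every integer $K\ge1$
\[
\Big|\int_{2^{-K}\le s<2^K,\ I(x,s)\cap G\ne\emptyset}\Phi\dd\nu\Big|\le C_{L,r_1,r_2,r_3}\int W_1W_2W_3 .
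\]
\end{theorem}

\section{Notation}

Dyadic intervals are half-open, and $3I$ is the concentric triple of $I$. The \emph{spectrum} of a function is the support of its Fourier transform. Implicit constants may depend on $L$, on the exponents and on the fixed bump functions. They never depend on $K$, on the scale $k$, or on the curve except through $L$.

Let $\vartheta$ be smooth and even, equal to $0$ on $[-1,1]$ and to $\pi/2$ off $(-2,2)$, and put $\varphi=\cos^2\vartheta$. Then $2\varphi(1-\varphi)=\rho^2$, where $\rho=\sqrt2\sin\vartheta\cos\vartheta$ is smooth and supported in $[-2,2]$. Let $S_k$ and $R_k$ be the multiplier operators with symbols $\varphi(2^{-k}\xi)$ and $\rho(2^{-k}\xi)$. Put $\Delta_k=S_{k+1}-S_k$; its symbol is supported in $2^k\le|\xi|\le2^{k+2}$.

We write $\|a\|_{BV}$ for the total variation of $a$ on $\R$, and $\|c\|_*$ for the total mass of the distribution $\partial_u\partial_vc$. A function $a$ vanishing off a compact interval $J$ is almost everywhere a superposition of characteristic functions of subintervals of $J$, with total mass $\|a\|_{BV}$. Likewise, a function $c$ vanishing off $J\times J$ is a superposition of characteristic functions of subrectangles, with total mass $\|c\|_*$. By the product rule, if $a,b$ are supported in $[-C2^k,C2^k]$ and $\sigma$ is a fixed smooth function, then
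\begin{equation}\label{product}
\|a(u)b(v)\sigma(2^{-k}u,2^{-k}v)\|_*\lesssim\|a\|_{BV}\|b\|_{BV}.
\end{equation}

We use two published results. The first is \cite[Theorem 1.2]{OSTTW}:
\begin{equation}\label{osttw}
\|V^rf\|_q\lesssim\|f\|_q\qquad\text{if }1<q<\infty\text{ and }r>\max(2,q').
\end{equation}
By approximation and Fatou's lemma this holds for all $f\in L^2\cap L^q$. The second is multilinear Marcinkiewicz interpolation \cite[Corollary 1.1]{GLLZ}. If a bilinear operator maps $L^{p_1}\times L^{p_2}$ to $L^{p,\infty}$, with $1/p=1/p_1+1/p_2$, at three non-collinear points $(1/p_1,1/p_2)\in(0,1)^2$, then it is of strong type inside their triangle. The resulting bound depends only on the exponents and the three given bounds.

\section{Tiles and trees}

Our notion of size rests on the following lemma, and above all on its last part.

\begin{lemma}\label{var}
Let $f\in L^2$ and let $\omega$ be an interval, assumed compact in (b) and (c).
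\begin{enumerate}
\item[(a)] If $\omega_n\subset\omega$ are nonoverlapping, then $\sum_n(V^r_{\omega_n}f)^r\le(V^r_\omega f)^r$.
\item[(b)] If $m$ vanishes off $\omega$, then $|(m\widehat f\,)^\vee|\le\|m\|_{BV}V^r_\omega f$.
\item[(c)] For all $x,y$ we have $V^r_\omega f(y)\le(1+2\pi|\omega||x-y|)\,V^r_\omega f(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate, and (b) follows by superposition. For $[a,b]\subset\omega$ and $h=y-x$, integration by parts gives
\[
\pi_{[a,b]}f(y)=e^{2\pi\ii bh}\pi_{[a,b]}f(x)-2\pi\ii h\int_a^be^{2\pi\ii\xi h}\pi_{[a,\xi]}f(x)\dd\xi .
\]
Hence $|\pi_{[a,b]}f(y)|\le(1+2\pi|\omega||h|)V^r_{[a,b]}f(x)$. Now sum $r$-th powers and use (a).
\end{proof}

For a compact interval $J$ put $\V_i(J,x)=V^{r_i}_{\gamma_i(J)}f_i(x)$. If $a$ vanishes off $J$ and $c$ vanishes off $J\times J$, then superposition and Lemma \ref{var}(c) give
\begin{gather}
|f_i[a]|\le\|a\|_{BV}\V_i(J,\cdot),\qquad |T[c]|\le\|c\|_*\V_1(J,\cdot)\V_2(J,\cdot),\label{symbol}\\
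\V_i(J,y)\le(1+2\pi L|J||x-y|)\,\V_i(J,x).\label{slow}
\end{gather}

\begin{definition}
Let $J_{t,s}=[t-s,t+s]$. A \emph{tile} is a pair $P=(I(x,s),J_{t,s})$. We write $(I,J)\le(I',J')$ if $I\supset I'$ and $J\subset J'$. The \emph{$i$-size} of a tile is
\[
\size_i(I,J)=\inf_{y\in I}\V_i(J,y).
\]
We identify a set of tiles with the set of all points $(x,t,s)$ whose tile belongs to it.
\end{definition}

Sizes increase with the order. They are measurable functions of $(x,t,s)$, because $\V_i(J_{t,s},y)$ is continuous in $y$ and lower semicontinuous in $(t,s)$. By \eqref{symbol} and \eqref{slow}, if $P$ is the tile of $(x,t,s)$, then
\begin{equation}\label{onetile}
|\Phi(x,t,s)|\lesssim\size_1(P)\size_2(P)\size_3(P).
\end{equation}

\begin{definition}
Let $I_0$ be a dyadic interval of length $2^{-k_0}$. A \emph{stopping family} in $I_0$ is a sequence $I_0\supset E_{k_0}\supset E_{k_0+1}\supset\cdots$, empty from some point on, in which $E_k$ is a union of dyadic intervals of length $2^{-k}$. We let $\tau(x)$ be the least $k\ge k_0$ with $x\notin E_k$. The \emph{tree} with this family and with center $t_0$ is
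\[
\bS=\bigcup_{k\ge k_0}\big\{(x,t,s):x\in E_k,\ 2^k\le s<2^{k+1},\ |t-t_0|\le s\big\}.
\]
\end{definition}

Let $N$ be the least integer with $2^N\ge32L$, and let $M=N+2$. The following is the single tree estimate.

\begin{proposition}\label{tree}
Let $\bS$ be a tree and put $J_k^*=[t_0-2^{k+M},t_0+2^{k+M}]$. Suppose that $\V_i(J_k^*,x)\le\lambda_i$ for all $i$, all $k\ge k_0$ and all $x\in E_k$. Then
\[
\Big|\int_{\bS}\Phi\dd\nu\Big|\lesssim\lambda_1\lambda_2\lambda_3|I_0|.
\]
\end{proposition}

\section{Size estimates}

In this section $(E_k)_{k\ge0}$ is a stopping family in an interval $I_0$ of length $1$. Scales with $E_k=\emptyset$ are ignored. A function $H$ is \emph{$k$-bounded} if
\[
|H(y)|\le C(1+2^k\dist(y,E_k))^C\qquad\text{for all }y,
\]
with $C$ independent of $k$. Products of boundedly many $k$-bounded functions are $k$-bounded.

\begin{lemma}\label{osc}
We have $\sum_k|\int_{E_k}H_k|\lesssim1$ in each of the following cases:
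\begin{enumerate}
\item[(a)] $H_k=G_k'$, where $G_k\in C^1$ and $|G_k|\lesssim2^{-k}$ on $E_k$;
\item[(b)] $H_k$ is $k$-bounded and has spectrum in $\{c2^k\le|\xi|\le C2^k\}$, with fixed $c,C>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n_k$ be the number of boundary points of $E_k$. Then $n_0\le2$ and $n_{k+1}\le n_k+2^{k+2}|E_k\setminus E_{k+1}|$. Therefore
\[
\sum_k2^{-k}n_k\le4+4\sum_k|E_k\setminus E_{k+1}|\le8,
\]
which proves (a). For (b), take a Schwartz function $w$ with $\widehat w(\xi)=(2\pi\ii\xi)^{-1}$ for $c\le|\xi|\le C$, and apply (a) to $G_k=H_k*w(2^k\cdot)$.
\end{proof}

We will often control a function only at some of the scales. The next lemma fills in the others.

\begin{lemma}\label{fill}
Let $\K$ be a set of nonnegative integers and let $j^+=\min\{k\in\K:k\ge j\}$. Let $\widetilde E_j$ be the union of the dyadic intervals of length $2^{-j}$ that meet $E_{j^+}$, with $\widetilde E_j=\emptyset$ if $j^+$ does not exist. Then $(\widetilde E_j)_{j\ge0}$ is a stopping family, $\widetilde E_j\subset E_j$, and $\widetilde E_k=E_k$ for $k\in\K$. Moreover, if $V^r_{[-A2^k,A2^k]}g\lesssim1$ on $E_k$ for all $k\in\K$, then $V^r_{[-A2^j,A2^j]}g\lesssim_A1$ on $\widetilde E_j$ for all $j$.
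\end{lemma}

\begin{proof}
The statements about the sets hold because $j^+$ is nondecreasing in $j$ and $E_{j^+}\subset E_j$. Each point of $\widetilde E_j$ lies within $2^{-j}$ of $E_{j^+}$, so the last statement follows from Lemma \ref{var}(c).
\end{proof}

Our size contains no square function. One can nevertheless be recovered on a stopping family.

\begin{lemma}\label{square}
Let $l\in\Z$ and $g\in L^2$. Suppose that $V^r_{[-2^{k+l+2},2^{k+l+2}]}g\lesssim1$ on $E_k$ for all $k$ in a set $\K$. Then
\[
\sum_{k\in\K}\int_{E_k}|\Delta_{k+l}g|^2\lesssim_l1 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{fill} we may assume that $\K$ contains every scale. With $n=k+l$, write
\begin{align*}
H_k(x)&:=|S_{n+1}g(x)|^2-|S_ng(x)|^2-|\Delta_ng(x)|^2-|R_ng(x)|^2\\
&=\iint b(2^{-n}\xi,2^{-n}\xi')\,\widehat g(\xi)\overline{\widehat g(\xi')}\,e^{2\pi\ii x(\xi-\xi')}\dd\xi\dd\xi'.
\end{align*}
Here $b$ is a fixed smooth function supported in $[-4,4]^2$. Since $\varphi(\xi/2)=1$ on the support of $\varphi$,
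\[
b(\xi,\xi)=2\varphi(\xi)(1-\varphi(\xi))-\rho(\xi)^2=0 .
\]
Thus $b(\xi,\xi')/(\xi-\xi')$ is smooth and supported in $[-4,4]^2$. It follows that $H_k=G_k'$, where $G_k$ is a superposition, of total mass $O(2^{-n})$, of products $\pi_\omega g\,\overline{\pi_{\omega'}g}$ with $\omega,\omega'\subset[-2^{n+2},2^{n+2}]$. Lemma \ref{osc}(a) gives $\sum_k|\int_{E_k}H_k|\lesssim1$. Hence
\[
\sum_k\int_{E_k}|\Delta_{k+l}g|^2\le\int_{E_0}\sum_{0\le k<\tau(x)}\big(|S_{k+l+1}g|^2-|S_{k+l}g|^2\big)\dd x+O(1).
\]
The sum telescopes and is at most $|S_{\tau(x)+l}g(x)|^2$. This is $O(1)$ by Lemma \ref{var}(b), because $x\in E_{\tau(x)-1}$.
\end{proof}

\section{Proof of Proposition \ref{tree}}

After a dyadic dilation we have $k_0=0$. Replace $\gamma_i$ by $\gamma_i(t_0+\cdot)-\gamma_i(t_0)$ and $f_i$ by $e^{-2\pi\ii\gamma_i(t_0)x}f_i$. The modulations cancel in $\Phi$, so we may assume $t_0=0$ and $\gamma_i(0)=0$. By homogeneity we take $\lambda_i=1$.

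By \eqref{symbol} and \eqref{slow}, $f_i[a]$ and $T[c]$ are $k$-bounded whenever $a$ and $c$ vanish off $J_k^*$ and $J_k^*\times J_k^*$ respectively, and $\|a\|_{BV},\|c\|_*\lesssim1$. Put
\[
Z_k=S_{k+N}f_3 .
\]
By \eqref{curve} we have
\begin{equation}\label{f3}
V^{r_3}_{[-2^{k+N+2},2^{k+N+2}]}f_3\le1\quad\text{on }E_k .
\end{equation}
So $S_jf_3$ is $k$-bounded for $j\le k+N+1$, and in particular $Z_k$ and $Z_{k+1}$ are. The symbol $\varphi(2^{-k-N}\cdot)$ equals $1$ on $\gamma_3([-2^{k+5},2^{k+5}])$.

\begin{lemma}\label{para}
Let $\K$ be a set of scales. The following hold for $(E_k)$, and equally for any stopping family contained in it.
\begin{enumerate}
\item[(a)] If $H_k$ is $k$-bounded with spectrum in $[-2^{k+N-1},2^{k+N-1}]$ for $k\in\K$, then
\[
\sum_{k\in\K}\Big|\int_{E_k}H_k\,\overline{(Z_{k+1}-Z_k)}\Big|\lesssim1 .
\]
\item[(b)] Let $g\in L^2$ have spectrum in $[0,\infty)$. For $k\in\K$, suppose that $V^r_{[0,2^{k+2}]}g\lesssim1$ on $E_k$, and that $H_k$ is $k$-bounded with spectrum in $[0,2^{k+2}]$. Then
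\[
\sum_{k\in\K}\Big|\int_{E_k}\Delta_kg\cdot H_k\,\overline{Z_k}\Big|\lesssim1 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The spectrum of $Z_{k+1}-Z_k$ lies in $2^{k+N}\le|\xi|\le2^{k+N+2}$, so (a) follows from Lemma \ref{osc}(b).

In (b), the product $\Delta_kg\cdot H_k$ is $k$-bounded by Lemma \ref{var}, and has spectrum in $[2^k,2^{k+3}]$. Write
\[
Z_k=S_{k-2}f_3+\sum_{l=-2}^{N-1}\Delta_{k+l}f_3 .
\]
The first term is handled by Lemma \ref{osc}(b). For the others, use $|H_k|\lesssim1$ on $E_k$ and the Cauchy--Schwarz inequality, and apply Lemma \ref{square} to $g$ and, by \eqref{f3}, to $f_3$.
\end{proof}

Call a sequence of functions $(U_k)$ \emph{acceptable} if $|\sum_k\int_{E_k}U_k\overline{Z_k}|\lesssim1$.

\begin{lemma}\label{accept}
Let $\epsilon=1/(8L)$. The following sequences are acceptable:
\begin{enumerate}
\item[(a)] $T[c_{k+1}-c_k]$, where $c_k$ vanishes off $[-2^{k+3},2^{k+3}]^2$ and $\|c_k\|_*\lesssim1$;
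\item[(b)] $T[d_k]$, where $d_k$ vanishes off $[\epsilon2^k,2^{k+4}]^2$ and $\|d_k\|_*\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), write
\begin{equation}\label{leibniz}
T[c_{k+1}-c_k]\overline{Z_k}=\big(T[c_{k+1}]\overline{Z_{k+1}}-T[c_k]\overline{Z_k}\big)-T[c_{k+1}]\overline{(Z_{k+1}-Z_k)}.
\end{equation}
Lemma \ref{para}(a) applies to the last term. At $x\in E_0$, the sum over $k<\tau(x)$ of the first term telescopes to a quantity that is $O(1)$.

For (b), let $J_k'=[\epsilon2^{k-1},2^{k+5}]$. The spectrum of $T[d_k]$ lies in $\gamma_3([\epsilon2^k,2^{k+4}])$, while that of $Z_k-f_3[\chi_{J_k'}]$ avoids the interior of $\gamma_3(J_k')$. By \eqref{curve} and Lemma \ref{osc}(b), we may therefore replace $Z_k$ by $f_3[\chi_{J'_k}]$. The intervals $J_k'$ split into $O(1)$ disjoint families. So for $x\in E_0$, by \eqref{symbol}, \eqref{young} and Lemma \ref{var}(a),
\[
\sum_{k<\tau(x)}\big|T[d_k](x)\,f_3[\chi_{J_k'}](x)\big|\lesssim\prod_{i=1}^3\Big(\sum_{k<\tau(x)}\V_i(J_k',x)^{r_i}\Big)^{1/r_i}\lesssim\prod_{i=1}^3\V_i(J^*_{\tau(x)-1},x)\le1 .\qedhere
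\]
\end{proof}

We now prove the proposition in four steps.

\subsection*{Step 1: reduction to a bilinear symbol}
Let $2^k\le s<2^{k+1}$ and $|t|\le s$. The spectrum of $F_1F_2$ lies in $\gamma_3([t-\frac s4,t+\frac s4])$, and that of $F_3-Z_k$ avoids the interior of $\gamma_3([t-\frac s2,t+\frac s2])$. Hence
\[
\int_{2^k}^{2^{k+1}}\int_{|t|\le s}F_1F_2\overline{(F_3-Z_k)}\,\frac{\dd t\dd s}{s^2}
\]
satisfies the hypothesis of Lemma \ref{osc}(b). It remains to show that $T[\kappa_k]$ is acceptable, where
\[
\kappa_k(u,v)=\int_{2^k}^{2^{k+1}}\int_{|t|\le s}\phi_1\Big(\frac{u-t}s\Big)\phi_2\Big(\frac{v-t}s\Big)\frac{\dd t\dd s}{s^2}=\kappa_0(2^{-k}u,2^{-k}v).
\]
This is a smooth function supported in $\{v-u\ge2^{k-2},\ |u|,|v|\le2^{k+2}\}$. On the support of the integrand we have $v-\frac s4\le t\le u+\frac s4$. So the constraint $|t|\le s$ is redundant when $u\le2^{k-1}$ and $v\ge-2^{k-1}$, and \eqref{repro} gives
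\begin{equation}\label{kappa}
\kappa_k(u,v)=\Theta_{k+1}(v-u)-\Theta_k(v-u)\qquad\text{if }u\le2^{k-1},\ v\ge-2^{k-1}.
\end{equation}

Split $\kappa_k$ into its four quadrants. It vanishes for $v<0<u$. For $u<0<v$, use \eqref{kappa} and Lemma \ref{accept}(a) with $c_k=\Theta_k(v-u)\chi_{\{u<0<v\}}$.

The two remaining quadrants are equivalent. Indeed $\kappa_k(-v,-u)=\kappa_k(u,v)$. Up to complex conjugation, one passes from one quadrant to the other by replacing $(f_1,f_2,f_3)$ with $(\overline{f_2},\overline{f_1},\overline{f_3})$, replacing $(\gamma_1,\gamma_2)$ with $(-\gamma_2(-\cdot),-\gamma_1(-\cdot))$, and exchanging $r_1$ and $r_2$. We treat $u,v>0$.

\subsection*{Step 2: reduction to a paraproduct}
Define
\begin{gather*}
a_k(u)=\chi_{(0,2^{k+3})}(u)\,\varphi(2^{-k}\gamma_1(u)),\qquad b_k(v)=\chi_{(0,2^{k+3})}(v)\,\varphi(2^{-k}\gamma_2(v)),\\
c_k(u,v)=\chi_{(0,\epsilon2^k)}(u)\,\chi_{(0,\infty)}(v)\,\big(\Theta_k(v-u)-b_k(v)\big).
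\end{gather*}
The functions $a_k,b_k$ have variation $O(1)$ and equal $1$ on $(0,2^k/L]$. By \eqref{product}, $c_k$ is as in Lemma \ref{accept}(a). Define $d_k$ by
\[
\chi_{\{u,v>0\}}\kappa_k=a_k(u)\big(b_{k+1}(v)-b_k(v)\big)+(c_{k+1}-c_k)+d_k .
\]
Then $d_k$ vanishes off $(0,2^{k+4}]^2$, and $\|d_k\|_*\lesssim1$. If $0<u<\epsilon2^k$ and $v>0$, then $a_k(u)=1$, and \eqref{kappa} shows that $d_k(u,v)=0$. If $u>0$ and $0<v<\epsilon2^k$, then $\kappa_k$, $b_{k+1}-b_k$, $c_k$ and $c_{k+1}$ all vanish, so again $d_k(u,v)=0$. By Lemma \ref{accept}, it remains to show that
\[
X_k(Y_{k+1}-Y_k),\qquad\text{where }X_k=f_1[a_k],\quad Y_k=f_2[b_k],
\]
is acceptable. Note that $X_k$ and $Y_k$ have spectrum in $[0,2^{k+1}]$, and that $X_k,X_{k+1},Y_k,Y_{k+1}$ are $k$-bounded.

\subsection*{Step 3: two kinds of scales}
Let $\K_2$ be the set of $k\ge0$ with $\gamma_2(2^{k+3})\ge2^{k+2}$, and let $\K_1$ be the set of all other $k\ge0$. By \eqref{curve}, $\gamma_1(2^{k+3})\ge2^{k+2}$ for $k\in\K_1$. Put $g_i=\pi_{[0,\infty)}f_i$ for $i=1,2$. At a scale in $\K_i$, the sharp cutoff in the $i$-th factor has no effect:
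\begin{equation}\label{fast}
\begin{aligned}
k\in\K_1&\implies X_k=S_kg_1,\quad X_{k+1}=S_{k+1}g_1,\quad V^{r_1}_{[0,2^{k+2}]}g_1\le1\text{ on }E_k,\\
k\in\K_2&\implies Y_k=S_kg_2,\quad Y_{k+1}=S_{k+1}g_2,\quad V^{r_2}_{[0,2^{k+2}]}g_2\le1\text{ on }E_k .
\end{aligned}
\end{equation}
For $k\in\K_2$ our term is $\Delta_kg_2\cdot X_k$, and Lemma \ref{para}(b) applies. For $k\in\K_1$ we write
\[
X_k(Y_{k+1}-Y_k)=(X_{k+1}Y_{k+1}-X_kY_k)-\Delta_kg_1\cdot Y_{k+1}.
\]
Lemma \ref{para}(b) applies to the last term. Treating the first as in \eqref{leibniz}, we are left to prove
\begin{equation}\label{runs}
\Big|\sum_{k\in\K_1}\int_{E_k}(\Pi_{k+1}-\Pi_k)\Big|\lesssim1,\qquad\text{where }\Pi_k=X_kY_k\overline{Z_k}.
\end{equation}

\subsection*{Step 4: the transitions}
Split $\K_1$ into maximal runs $[m,n)$ of consecutive integers. The sum over a single run telescopes and contributes $O(1)$. We may therefore discard a run with $m=0$ or with $n=\infty$. Let $\mathcal R$ be the set of remaining runs, whose number is not under our control.

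At a point $x$, the sum $\sum_{m\le k<n}\chi_{E_k}(\Pi_{k+1}-\Pi_k)$ equals $\chi_{E_n}(\Pi_n-\Pi_m)$ unless $m<\tau(x)\le n$. The exception occurs for at most one run, and then the difference is $O(1)$. Thus
\begin{equation}\label{tele}
\sum_{[m,n)\in\mathcal R}\ \sum_{m\le k<n}\chi_{E_k}(\Pi_{k+1}-\Pi_k)=\sum_{[m,n)\in\mathcal R}\chi_{E_n}(\Pi_n-\Pi_m)+O(\chi_{I_0}).
\end{equation}
For a run in $\mathcal R$ we have $m,n-1\in\K_1$ and $m-1,n\in\K_2$. By \eqref{fast}, both factors are smooth truncations at the two ends of the run. That is,
\[
\Pi_m=\widetilde\Pi_m,\qquad \Pi_n=\widetilde\Pi_n,\qquad\text{where }\widetilde\Pi_j=S_jg_1\cdot S_jg_2\cdot\overline{Z_j}.
\]

Let $(\widetilde E_j)$ be the family that Lemma \ref{fill} associates with the set of right endpoints $n$ of the runs in $\mathcal R$. For $j$ in one of these runs,
\begin{equation}\label{both}
V^{r_i}_{[0,2^{j+2}]}g_i\lesssim1\quad\text{on }\widetilde E_j,\qquad i=1,2.
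\end{equation}
For $i=1$ this holds because $j\in\K_1$ and $\widetilde E_j\subset E_j$. For $i=2$ it follows from Lemma \ref{fill}, because every right endpoint lies in $\K_2$.

In particular, $\widetilde\Pi_j$ and $\widetilde\Pi_{j+1}$ are $O(1)$ on $\widetilde E_j$ for such $j$. So \eqref{tele} also holds with $\widetilde E,\widetilde\Pi$ in place of $E,\Pi$. Since $\widetilde E_n=E_n$, the sum on the right is the same in both versions. It therefore suffices to bound
\[
\sum_{[m,n)\in\mathcal R}\ \sum_{m\le j<n}\Big|\int_{\widetilde E_j}(\widetilde\Pi_{j+1}-\widetilde\Pi_j)\Big|.
\]
Now
\[
\widetilde\Pi_{j+1}-\widetilde\Pi_j=\Delta_jg_1\cdot S_{j+1}g_2\cdot\overline{Z_j}+\Delta_jg_2\cdot S_jg_1\cdot\overline{Z_j}+S_{j+1}g_1\cdot S_{j+1}g_2\cdot\overline{(Z_{j+1}-Z_j)} .
\]
By \eqref{both} and Lemma \ref{var}, we may apply Lemma \ref{para} to the family $(\widetilde E_j)$. Part (b) bounds the first two terms and part (a) bounds the third. This proves \eqref{runs}, and with it Proposition \ref{tree}. \qed

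\section{Proof of Theorem \ref{model}}

We may assume that $\int W_1W_2W_3<\infty$. For $\lambda=(\lambda_1,\lambda_2,\lambda_3)\in(2^\Z)^3$, let $\bP_\lambda$ be the set of tiles $P=(I,J_{t,s})$ with
\[
2^{-K}\le s<2^K,\qquad I\cap G\ne\emptyset,\qquad\lambda_i<\size_i(P)\le2\lambda_i\quad(i=1,2,3).
\]
By \eqref{onetile}, these sets partition the part of the domain of integration where $\Phi\neq0$, together with some points where $\Phi=0$. Fix $\lambda$.

\subsection*{Selecting and counting the tops}
Go through $k=-K,\dots,K-1$ in increasing order. At step $k$, select a maximal family of tiles $(I,J)\in\bP_\lambda$ with $|I|=2^{-k}$ whose rectangles $I\times J$ are disjoint from each other and from those selected before. Denote the selected tiles by $(I_n,J_n)$, and put $\mathcal N_\lambda=\sum_n\chi_{I_n}$.

Suppose that $\mathcal N_\lambda(x)\ge1$, and let $I$ be the shortest $I_n$ containing $x$. The intervals $J_n$ with $x\in I_n$ are pairwise disjoint, and each of them satisfies $\V_i(J_n,y)>\lambda_i$ for every $y\in I$. By Lemma \ref{var}(a),
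\[
\mathcal N_\lambda(x)\lambda_i^{r_i}\le V^{r_i}f_i(y)^{r_i}\qquad\text{for all }y\in I.
\]
Taking $y=x$ and then $y\in I\cap G$, we get $\mathcal N_\lambda(x)\le(W_i(x)/\lambda_i)^{r_i}$. Let $\theta=(\sum_i1/r_i)^{-1}$, which is less than $1$ by \eqref{young}. The geometric mean of these three bounds with weights $\theta/r_i$ gives
\begin{equation}\label{count}
\mathcal N_\lambda\le\prod_{i=1}^3\Big(\frac{W_i}{\lambda_i}\Big)^\theta\chi_{\{\lambda_i\le W_i\}} .
\end{equation}
In particular $\mathcal N_\lambda$ is integrable. Since $|I_n|>2^{-K}$, only finitely many tiles are selected, and we number them in any order.

\subsection*{Decomposing into trees}
Define
\[
\bU_n=\{(I,J):I\subset I_n,\ J\cap J_n\ne\emptyset\},\qquad \bT_n=(\bP_\lambda\cap\bU_n)\setminus\bigcup_{n'<n}\bU_{n'} .
\]
By maximality of the selection, the sets $\bT_n$ partition $\bP_\lambda$. We claim that
\begin{equation}\label{claim}
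\Big|\int_{\bT_n}\Phi\dd\nu\Big|\lesssim\lambda_1\lambda_2\lambda_3|I_n|.
\end{equation}

Let $\bD_n$ be the set of tiles $P=(I,J_{t,s})$ outside $\bigcup_{n'<n}\bU_{n'}$ such that $s<2^K$, $I\cap G\ne\emptyset$ and $\size_i(P)\le2\lambda_i$ for all $i$. This set has three properties:
\begin{enumerate}
\item[(i)] if $P\le P'$ and $P'\in\bD_n$, then $P\in\bD_n$;
\item[(ii)] $\bT_n\subset\bD_n\cap\bU_n$;
\item[(iii)] if $P\in\bD_n$ and $P\ge(I_n,J_n)$, then $P\in\bT_n$.
\end{enumerate}
The first two are immediate. The third holds because the lower bounds on $s$ and on the sizes are inherited from $(I_n,J_n)$.

Write $|I_n|=2^{-k_0}$, let $t_0$ be the center of $J_n$, and let $J_k^*$ be as in Proposition \ref{tree}. For $k\ge k_0$, let $E_k$ be the union of those dyadic intervals $I\subset I_n$ of length $2^{-k}$ which contain an interval $I'$, of length $2^{-k-M}$, such that $(I',J_k^*)\in\bD_n$. By (i), $(E_k)$ is a stopping family in $I_n$. By \eqref{slow}, $\V_i(J_k^*,x)\lesssim\lambda_i$ on $E_k$. Let $\bS$ be the tree with this family and center $t_0$. Proposition \ref{tree} gives \eqref{claim} with $\bS$ in place of $\bT_n$.

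It remains to compare the two sets. By (i) we have $\bS\subset\bD_n\cap\bU_n$. So by (ii) and \eqref{onetile}, $|\Phi|\lesssim\lambda_1\lambda_2\lambda_3$ on $\bS\cup\bT_n$, and it suffices to show that $\nu(\bS\triangle\bT_n)\lesssim|I_n|$.

Fix $x\in I_n$ and let $\tau=\tau(x)$. Consider a point $(x,t,s)\in\bU_n$. Then $s\ge2^{k_0}$, and $J_{t,s}$ meets $J_n\subset J_\tau^*$.
\begin{itemize}
\item If $s<2^\tau$ and $J_{t,s}\supset J_n$, then the point lies in $\bS$, and hence in $\bT_n$ by (iii).
\item If $s\ge2^\tau$ and $J_{t,s}\supset J^*_\tau$, then the point is not in $\bS$. It is not in $\bD_n$ either, since otherwise (i) would give $x\in E_\tau$. So it is not in $\bT_n$.
\end{itemize}
In the remaining cases, either one of the points $t\pm s$ lies in $J_n$, or $s\ge2^\tau$ and one of them lies in $J_\tau^*$. The set of such $(t,s)$ has $\mathrm dt\dd s/s^2$ measure at most
\[
2|J_n|2^{-k_0}+2|J_\tau^*|2^{-\tau}\lesssim1 .
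\]
Integrating in $x$ proves \eqref{claim}.

\subsection*{Summation}
By \eqref{claim} and \eqref{count},
\[
\sum_\lambda\Big|\int_{\bP_\lambda}\Phi\dd\nu\Big|\lesssim\int\sum_\lambda\lambda_1\lambda_2\lambda_3\,\mathcal N_\lambda\le\int\prod_{i=1}^3\sum_{\lambda_i\le W_i}\lambda_i^{1-\theta}W_i^\theta\lesssim\int W_1W_2W_3 .
\]
This proves Theorem \ref{model}. \qed

\section{Proof of Theorem \ref{domination} and of the bounds in the Banach range}\label{sec:banach}

If $\chi_{D_n}\to\chi_D$ almost everywhere and $f_i\in\X$, then $T_{D_n}(f_1,f_2)\to T_D(f_1,f_2)$ pointwise, and the trilinear forms converge as well. By Fatou's lemma, all of our estimates pass to such limits.

\subsection*{Monotone sets}
A nondecreasing $\gamma:\R\to[-\infty,\infty]$ is almost everywhere the limit of the increasing homeomorphisms
\[
\xi\mapsto\frac\xi n+n\int_\xi^{\xi+1/n}\max(-n,\min(\gamma,n)).
\]
We may therefore assume that $\gamma$ is itself an increasing homeomorphism. Then
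\begin{equation}\label{param}
\gamma_1=(\id+\gamma)^{-1},\qquad\gamma_2=\gamma\circ\gamma_1
\end{equation}
is a $1$-curve with $\gamma_3=\id$, and $\Lambda=\int T_{D_\gamma}(f_1,f_2)\overline{f_3}$. Theorem \ref{domination} for $D_\gamma$ now follows from \eqref{rep} and Theorem \ref{model} with $G=\R$.

\subsection*{Convex sets}
Up to a null set, a convex set has the form
\[
D=\{a<\xi_1<b,\ \gamma_-(\xi_1)<\xi_2<\gamma_+(\xi_1)\},
\]
where $\gamma_-$ is convex or identically $-\infty$, and $\gamma_+$ is concave or identically $+\infty$. By a limit, we may restrict $\xi_1$ to a compact subinterval of $(a,b)$, on which finite $\gamma_\pm$ are Lipschitz. Cut this interval where $\gamma_\pm'$ crosses $0$ and $-1$, and extend each arc affinely to $\R$. Then $T_D(f_1,f_2)$ becomes a signed sum of at most six terms $T_{D_\gamma}(\pi_\omega f_1,f_2)$. In each of them $\omega$ is an interval, $D_\gamma=\{\xi_2>\gamma(\xi_1)\}$, and one of the following holds:
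\begin{enumerate}
\item[(I)] $\gamma$ is nondecreasing;
\item[(II)] $\gamma$ is Lipschitz and $-1\le\gamma'\le0$;
\item[(III)] $\gamma$ is Lipschitz and $\gamma'\le-1$.
\end{enumerate}
Since $V^r(\pi_\omega f)\le V^rf$, we may ignore $\pi_\omega$. Case (I) has been treated. In case (III) we have $D_\gamma=\{\xi_1>\gamma^{-1}(\xi_2)\}$, so exchanging $f_1$ and $f_2$ reduces it to case (II).

In case (II), substitute $\zeta_1=\xi_1+\xi_2$ and $\zeta_2=-\xi_2$. Up to a null set, the complement of $D_\gamma$ becomes
\[
D'=\{\zeta_2+\gamma(\zeta_1+\zeta_2)>0\}.
\]
This set is monotone, since $\zeta_2+\gamma(\zeta_1+\zeta_2)$ is nonincreasing in $\zeta_1$ and nondecreasing in $\zeta_2$. The substitution gives
\begin{equation}\label{adjoint}
\int\big(f_1f_2-T_{D_\gamma}(f_1,f_2)\big)\overline{f_3}=\overline{\int T_{D'}(f_3,\overline{f_2})\,\overline{f_1}} .
\end{equation}
We have $V^r\overline f=V^rf$, and $|f|\le V^rf$ for $f\in\X$. As \eqref{young} is symmetric, case (II) follows from the monotone case. This proves Theorem \ref{domination}. \qed

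\subsection*{The Banach range}
If $1<p_1,p_2,p_3<\infty$ and $\sum_i1/p_i=1$, then at most one $p_i$ is less than $2$. Hence $\sum_i\min(\frac12,\frac1{p_i'})>1$, and we can choose $r_i>\max(2,p_i')$ satisfying \eqref{young}. Theorem \ref{domination}, H\"older's inequality and \eqref{osttw} now give \eqref{holder} for all convex and all monotone sets, and for all $f_i\in\X\cap L^{p_i}$. This proves the first statement of Theorem \ref{convex}. The second is proved in the appendix.

For Corollary \ref{sums}, superposition gives $V^{r_i}f^i_\mu\le V^{r_i}_{\omega^i_\mu}f_i$. By \eqref{young} and Lemma \ref{var}(a),
\[
\sum_\mu\prod_{i=1}^3V^{r_i}f^i_\mu\le\prod_{i=1}^3\Big(\sum_\mu\big(V^{r_i}_{\omega^i_\mu}f_i\big)^{r_i}\Big)^{1/r_i}\le\prod_{i=1}^3V^{r_i}f_i .
\]
Apply Theorem \ref{domination} to each term and conclude as before. \qed

\section{Proof of Theorems \ref{lac} and \ref{monotone}}

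To go below $p=1$ we remove an exceptional set. This requires the dual function to be tested against smooth wave packets, which is the case when its frequency is the parameter of the curve.

\begin{lemma}\label{weak}
Let $\{i,i',j\}=\{1,2,3\}$, and consider an $L$-curve with $\gamma_j=\id$. Let $1<p_i,p_{i'}<\infty$ and $1\le1/p:=1/p_i+1/p_{i'}<3/2$. Let $f_i,f_{i'}\in\X$ satisfy $\|f_i\|_{p_i}=\|f_{i'}\|_{p_{i'}}=1$. Then every set $E$ with $0<|E|<\infty$ has a subset $E'$, independent of the curve, such that $|E'|\ge|E|/2$ and
\[
|\Lambda|\lesssim|E|^{1-1/p}\qquad\text{whenever }|f_j|\le\chi_{E'}.
\]
\end{lemma}

\begin{proof}
The assumptions imply $\min(\frac12,\frac1{p_i'})+\min(\frac12,\frac1{p_{i'}'})>\frac12$. So we can choose $r_l>\max(2,p_l')$ for $l=i,i'$, and $r_j>2$, such that \eqref{young} holds. Put
\[
A_l=C|E|^{-1/p_l},\qquad G=\{V^{r_i}f_i\le A_i,\ V^{r_{i'}}f_{i'}\le A_{i'}\}.
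\]
By \eqref{osttw}, $|\R\setminus G|\le|E|/6$ if $C$ is large. Let $\mathcal Q$ be the collection of maximal dyadic intervals contained in $\R\setminus G$, and let $E'=E\setminus\bigcup_{Q\in\mathcal Q}3Q$. We split the integral in \eqref{rep} according to whether $I(x,s)$ meets $G$. It suffices to bound each part by $A_iA_{i'}|E|$.

For the first part, let $q_l=2p_l/p\ge p_l$, so that $1/q_i+1/q_{i'}=1/2$. By \eqref{osttw},
\[
\|W_l\|_{q_l}\le A_l^{1-p_l/q_l}\|V^{r_l}f_l\|_{p_l}^{p_l/q_l}\lesssim A_l|E|^{1/q_l},\qquad\|W_j\|_2\lesssim|E|^{1/2}.
\]
Theorem \ref{model} and H\"older's inequality give the required bound.

In the second part, $x\in Q$ and $s\ge1/|Q|$ for some $Q\in\mathcal Q$. The parent of $Q$ contains a point $y\in G$. By \eqref{symbol} and \eqref{slow} we have $|F_l(x,t,s)|\lesssim s|Q|\,\V_l(J_{t,s},y)$ for $l=i,i'$. For each $t$ the intervals $J_{t+2ns,s}$, $n\in\Z$, are nonoverlapping. Hence Lemma \ref{var}(a) gives
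\[
\|F_l(x,\cdot,s)\|_{L^{r_l}(\mathrm dt/s)}\lesssim s|Q|A_l .
\]
Since $\gamma_j=\id$,
\[
F_j(x,t,s)=\int f_j(z)\,s\,\phi_j^\vee(s(x-z))\,e^{2\pi\ii t(x-z)}\dd z,
\]
and $|x-z|\ge|Q|$ wherever $f_j(z)\ne0$. The triangle inequality and Plancherel's theorem in $t$ give
\[
\|F_j(x,\cdot,s)\|_{L^q(\mathrm dt/s)}\lesssim(s|Q|)^{-3}
\]
for $q=\infty$ and $q=2$, and hence for all $q\ge2$. Take $1/q=1-1/r_i-1/r_{i'}$, which lies in $(0,\frac12)$. By H\"older's inequality, the second part is at most a constant times
\[
\sum_{Q\in\mathcal Q}|Q|\int_{1/|Q|}^\infty\frac{A_iA_{i'}}{s|Q|}\,\frac{\dd s}s\lesssim A_iA_{i'}|E| .\qedhere
\]
\end{proof}

Since $E'$ does not depend on the curve, the lemma passes to almost everywhere limits of regions with a common $L$. Taking for $E$ a level set of the bilinear operator dual to $f_j$, we see that this operator maps $L^{p_i}\times L^{p_{i'}}$ to $L^{p,\infty}$.

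For a monotone set, use \eqref{param} and $j=3$. Together with Section \ref{sec:banach}, this gives uniform weak type bounds throughout the range \eqref{range}. That range is open, so interpolation gives strong type bounds. This proves the sufficiency in Theorem \ref{monotone}. The necessity is proved in the appendix.

For Theorem \ref{lac}, decompose $T_D$ as in Section \ref{sec:banach}. The projections $\pi_\omega$ are uniformly bounded on $L^{p_1}$, and case (I) has just been treated. By the hypothesis on $D$, we may now take $\gamma'\ge-1+\delta$ in case (II) and $\gamma'\le-1-\delta$ in case (III). The latter reduces to the former, with $\delta/2$ in place of $\delta$.

In case (II), the set $D'$ is the epigraph of the function $\widetilde\gamma$ defined by $\widetilde\gamma(t+\gamma(t))=-\gamma(t)$. This function is nondecreasing and $1/\delta$-Lipschitz. So $D'$ is a limit of the regions above the $L$-curves
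\[
\gamma_1=\id,\qquad\gamma_2=\widetilde\gamma+\tfrac1n\id,\qquad L=2+1/\delta .
\]
On the right side of \eqref{adjoint}, the dual function $f_3$ occupies the first slot. Lemma \ref{weak} with $j=1$ therefore gives weak type bounds for $f_1f_2-T_{D_\gamma}(f_1,f_2)$ when $2/3<p\le1$. Interpolating as before proves Theorem \ref{lac}. \qed

\section{Appendix: Necessary conditions}

\subsection*{Degenerate half-planes}
For $D=\{\xi_1>0\}$ we have $T_D(f_1,f_2)=(\pi_{(0,\infty)}f_1)f_2$. If \eqref{holder} holds, then taking the supremum over $f_2$ shows that $\pi_{(0,\infty)}$ is bounded on $L^{p_1}$. This forces $1<p_1<\infty$. In the same way, $\{\xi_2>0\}$ forces $1<p_2<\infty$. For $D=\{\xi_1+\xi_2>0\}$ we have $T_D(f_1,f_2)=\pi_{(0,\infty)}(f_1f_2)$. When $\int f_1f_2\ne0$, this function has size comparable to $1/|x|$ at infinity, which forces $p>1$.

The best constant in \eqref{holder} is unchanged when $D$ is translated or dilated, and every half-plane is a limit of discs. This proves the second statement of Theorem \ref{convex}. The half-planes $\{\xi_1<0\}$ and $\{\xi_2>0\}$ are monotone, so $1<p_1,p_2<\infty$ is also necessary in Theorem \ref{monotone}.

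\subsection*{The condition $p>2/3$}
We use random signs, as in Lacey \cite{La}. To exclude the endpoint we use many scales at once, in the spirit of the counterexample of Cowling and Tao \cite{CT} for Rubio de Francia's inequality.

Suppose that \eqref{holder} holds uniformly over monotone sets for some $p\le2/3$. Let $R=K2^K$. Partition $[0,R)$ into intervals $\omega_n$ so that, for each $1\le k\le K$, exactly $2^{K-k}$ of them have length $2^k$. Given signs $\varepsilon_n$, let $\gamma_\varepsilon$ be the identity off $[0,R)$. On $\omega_n$, let it equal the left endpoint of $\omega_n$ if $\varepsilon_n=1$, and the right endpoint otherwise. Then $\gamma_\varepsilon$ is nondecreasing, and almost everywhere
\[
\chi_{D_{\gamma_\varepsilon}}-\chi_{D_{\gamma_{-\varepsilon}}}=\sum_n\varepsilon_n\chi_{\omega_n\times\omega_n}.
\]
Take $\widehat{f_1}=\widehat{f_2}=\varphi(\cdot/R)$, so that $\|f_1\|_{p_1}\|f_2\|_{p_2}\approx R^{2-1/p}$. Khintchine's inequality gives
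\[
\int\Big(\sum_n|\chi_{\omega_n}^\vee|^4\Big)^{p/2}\lesssim R^{2p-1}=K^{2p-1}2^{K(2p-1)} .
\]
If $|\omega_n|=2^k$, then $|\chi_{\omega_n}^\vee|\gtrsim2^k$ on $(2^{-k-2},2^{-k-1}]$. As $p\le2/3$, the left side is at least a constant times
\[
\sum_{k=1}^K2^{-k}\big(2^{K-k}2^{4k}\big)^{p/2}=2^{Kp/2}\sum_{k=1}^K2^{k(3p/2-1)}\ge K2^{K(2p-1)} .
\]
Thus $K^{2-2p}\lesssim1$ for all $K$, a contradiction. This completes the proof of Theorem \ref{monotone}. \qed

\begin{thebibliography}{99}

\bibitem{CHL} J. Chen, M. Hsu and F. Y.-H. Lin, \emph{A sharp H\"ormander condition for bilinear Fourier multipliers with Lipschitz singularities}, arXiv:2403.04721.

\bibitem{C} V. Ciccone, \emph{A note on bilinear multipliers with convex singularities}, arXiv:2505.04517.

\bibitem{CT} M. Cowling and T. Tao, \emph{Some light on Littlewood--Paley theory}, Math. Ann. 321 (2001).

\bibitem{DG} C. Demeter and S. Z. Gautam, \emph{Bilinear Fourier restriction theorems}, arXiv:1201.2724.

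\bibitem{DP} F. Di Plinio, \emph{The critical line for modulation invariant bilinear multipliers}, arXiv:2611.02768.

\bibitem{DMT} Y. Do, C. Muscalu and C. Thiele, \emph{Variational estimates for the bilinear iterated Fourier integral}, arXiv:1605.00574.

\bibitem{DT} Y. Do and C. Thiele, \emph{$L^p$ theory for outer measures and two themes of Lennart Carleson united}, Bull. Amer. Math. Soc. 52 (2015).

\bibitem{GL1} L. Grafakos and X. Li, \emph{Uniform bounds for the bilinear Hilbert transforms, I}, Ann. of Math. 159 (2004).

\bibitem{GL2} L. Grafakos and X. Li, \emph{The disc as a bilinear multiplier}, Amer. J. Math. 128 (2006).

\bibitem{GLLZ} L. Grafakos, L. Liu, S. Lu and F. Zhao, \emph{The multilinear Marcinkiewicz interpolation theorem revisited: the behavior of the constant}, J. Funct. Anal. 262 (2012).

\bibitem{La} M. Lacey, \emph{The bilinear maximal functions map into $L^p$ for $2/3<p\le1$}, Ann. of Math. 151 (2000).

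\bibitem{LT1} M. Lacey and C. Thiele, \emph{$L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$}, Ann. of Math. 146 (1997).

\bibitem{LT2} M. Lacey and C. Thiele, \emph{On Calder\'on's conjecture}, Ann. of Math. 149 (1999).

\bibitem{Li} X. Li, \emph{Uniform bounds for the bilinear Hilbert transforms, II}, Rev. Mat. Iberoam. 22 (2006).

\bibitem{Ly} T. Lyons, \emph{Differential equations driven by rough signals}, Rev. Mat. Iberoam. 14 (1998).

\bibitem{M} C. Muscalu, \emph{$L^p$ estimates for multilinear operators given by singular symbols}, Ph.D. thesis, Brown University, 2000.

\bibitem{MTT} C. Muscalu, T. Tao and C. Thiele, \emph{Uniform estimates on multi-linear operators with modulation symmetry}, J. Anal. Math. 88 (2002).

\bibitem{O} R. Oberlin, \emph{A Marcinkiewicz maximal-multiplier theorem}, arXiv:1110.1065.

\bibitem{OSTTW} R. Oberlin, A. Seeger, T. Tao, C. Thiele and J. Wright, \emph{A variation norm Carleson theorem}, J. Eur. Math. Soc. 14 (2012); arXiv:0910.1555.

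\bibitem{ST} O. Saari and C. Thiele, \emph{Paraproducts for bilinear multipliers associated with convex sets}, arXiv:2102.10305.

\bibitem{T} C. Thiele, \emph{A uniform estimate}, Ann. of Math. 156 (2002).

\bibitem{UW} G. Uraltsev and M. Warchalski, \emph{The full range of uniform bounds for the bilinear Hilbert transform}, arXiv:2205.09851.

\bibitem{Y} L. C. Young, \emph{An inequality of the H\"older type, connected with Stieltjes integration}, Acta Math. 67 (1936).

\end{thebibliography}

\end{document}
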